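\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The location of pulled and pushmi-pullyu fronts\\ for general monostable reactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study monostable reaction-diffusion equations whose minimal speed is linearly determined, with no structural assumption on the reaction. We characterize the initial conditions that converge in shape to the minimal traveling wave, and locate the front up to $o(1)$ for every one of them. In particular, we find necessary and sufficient conditions for the logarithmic delay of pulled and of pushmi-pullyu fronts. We then establish the universal corrections of orders $1/\sqrt t$ and $(\log t)/t$ in both regimes, under a moment condition that is again necessary and sufficient. The main tool is a conservation law whose error is quadratic in the shape defect function.
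\end{abstract}

\section{Introduction}

This paper concerns the position of the front in the Cauchy problem
\be\label{e.rde}
u_t=u_{xx}+f(u),\qquad u(0,x)=u_0(x),\qquad x\in\R.
\ee
The initial condition $u_0:\R\to[0,1]$ is measurable and is not almost everywhere zero, and
\be\label{e.f}
f\in C^2([0,1]),\qquad f(0)=f(1)=0,\qquad f'(0)=1,\qquad f>0\ \text{ on }(0,1).
\ee

\subsubsection*{Traveling waves, pulled and pushmi-pullyu fronts}

Equation (\ref{e.rde}) has a traveling wave $U_c(x-ct)$ connecting $1$ to $0$ for each $c\ge c_*$, where $c_*\ge2$. The profile is decreasing and unique up to translation \cite{AW}. We assume throughout that $c_*=2$; the pushed case $c_*>2$ is not considered. Fix a translate $U$ of the minimal wave. There are $\kappa>0$ and $\ell\in\{0,1\}$ such that
\be\label{e.tail}
U(y)\sim\kappa y^\ell e^{-y}\quad\text{as }y\to+\infty,\qquad\text{and we set }\ d=2\ell+1.
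\ee
The front is called \emph{pulled} if $\ell=1$ and \emph{pushmi-pullyu} if $\ell=0$. We say that $u$ \emph{converges in shape} if there is $m(t)\to+\infty$ such that
\be\label{e.shape}
\sup_{x\ge0}|u(t,x)-U(x-m(t))|\to0\quad\text{as }t\to+\infty.
\ee
If $\liminf_{x\to-\infty}u_0>0$, then $u\to1$ uniformly on $x\le0$, and the supremum may be taken over $\R$.

\subsubsection*{Earlier results on the front location}

For rapidly decaying $u_0$, the expected asymptotics is
\be\label{e.log}
m(t)=2t-\frac d2\log t+x_0+o(1).
\ee
For Fisher-KPP reactions this is Bramson's theorem \cite{Bramson}, which also identifies the optimal class of initial conditions; see \cite{Lau,HNRR,AGX,Zhang} for analytic approaches. For general reactions with $f'(1)<0$ and front-like $u_0$ vanishing near $+\infty$, Giletti \cite{Giletti} obtained (\ref{e.log}) with an error $O(1)$ when $\ell=1$ and $o(\log t)$ when $\ell=0$. Avery and Scheel \cite{AS} treated open classes of steep initial conditions when $\ell=1$.

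Our starting point is the paper of An, Henderson and Ryzhik \cite{AHR}. They proved (\ref{e.log}) in both regimes for
\[
f(u)=u(1-\alpha(u))\big(1+\chi\,(u\alpha(u))'\big),\qquad 0\le\chi\le1,
\]
with $\alpha$ increasing and convex, when $u_0$ vanishes near $+\infty$ and is steeper than $U$. In \cite{AHR2} they obtained the rate $1/t$ in (\ref{e.shape}), again for steep initial conditions and under additional assumptions on $f$. More recently, Berestycki, Penington and Tough \cite{BPT} found sharp conditions on the initial data for a related free boundary problem. They point out that such conditions were not known for reaction-diffusion equations in the pushmi-pullyu regime.

The vanishing terms in (\ref{e.log}) have been studied formally in \cite{EvS,BBD1,BBD2,Derrida}. In particular, Ebert and van Saarloos \cite{EvS} predicted the $1/\sqrt t$ term in both regimes. For the Fisher-KPP equation with step-like data, this term was established in \cite{NRR}, and Graham \cite{Graham} carried the expansion to precision $o(1/t)$. We know of no rigorous result on these terms for pushmi-pullyu fronts.

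\subsection{Main results}

Let $G_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$ be the heat kernel, and define
\[
M_n=\int_0^\infty x^ne^xu_0(x)\,dx,\qquad
\Lambda(t,x)=\frac{e^t}{t^\ell}\int_\R G_t(x-z)\,|z|^\ell u_0(z)\,dz.
\]

\begin{thm}\label{t.main}
Let $f$ satisfy (\ref{e.f}), with $c_*=2$. Then $u$ converges in shape if and only if
\be\label{e.basin}
\int_0^\infty e^{\lambda x}u_0(x)\,dx<\infty\quad\text{for every }\lambda<1.
\ee
In that case $m(t)=2t+o(t)$, and there is $\Lambda_\infty\in(0,\infty)$ such that
\be\label{e.formula}
\Lambda(t,m(t))\to\Lambda_\infty\quad\text{as }t\to+\infty.
\ee
(i) If $M_\ell<\infty$, then (\ref{e.log}) holds for some $x_0\in\R$.\\
(ii) If $M_\ell=\infty$, then $m(t)-2t+\frac d2\log t\to+\infty$ and $\Lambda_\infty=2^{\ell-1}\kappa$.
\end{thm}

We will see that $\partial_x\log\Lambda\to-1$ when $x=2t+o(t)$, so (\ref{e.formula}) determines $m(t)$ up to $o(1)$. When $\ell=0$, the function $\Lambda$ solves $\Lambda_t=\Lambda_{xx}+\Lambda$ with initial condition $u_0$. Thus \emph{a pushmi-pullyu front follows a level set of the linearized equation up to $o(1)$}. No regularity of the tail of $u_0$ is required. As an example, if $u_0(x)\sim x^ke^{-x}$, then (\ref{e.formula}) gives, up to a constant and $o(1)$,
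\[
m(t)=2t+\frac{k-\ell}2\log t\ \ \text{ if }k>-1-\ell,\qquad
m(t)=2t-\frac d2\log t+\log\log t\ \ \text{ if }k=-1-\ell.
\]

From now on, $m(t)\ge0$ is fixed by $u(t,m(t))=U(0)$. This point is unique for large $t$.

\begin{thm}\label{t.fine}
Let $f$ satisfy (\ref{e.f}), with $c_*=2$, and let $M_\ell<\infty$. Then, for large $t$,
\be\label{e.rate}
|u(t,m(t)+y)-U(y)|\le \frac Ct\,e^{-y/2}\quad\text{for all }y\in\R.
\ee
(i) If the front is pulled, then $M_3<\infty$ is necessary and sufficient for
\[
m(t)=2t-\frac32\log t+x_0-\frac{3\sqrt\pi}{\sqrt t}+\frac98(5-6\log2)\frac{\log t}t+O\Big(\frac1t\Big).
\]
(ii) If the front is pushmi-pullyu, then $M_2<\infty$ is necessary and sufficient for
\[
m(t)=2t-\frac12\log t+x_0-\frac{\sqrt\pi}{2\sqrt t}+\frac{1-\log2}4\,\frac{\log t}t+O\Big(\frac1t\Big).
\]
\end{thm}

The expansion in (i), and the condition $M_3<\infty$, were predicted by Berestycki, Brunet and Derrida \cite{BBD1,BBD2}.

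\subsection{Key elements of the proofs}

We use the shape defect function of \cite{AHR}, namely $w=-u_x-\eta(u)$, where $-U'=\eta(U)$. In \cite{AHR}, the signs of $w$ and $\alpha''$ control errors that are linear in $w$. Here neither sign is available. Instead, when $\ell=0$, we replace the exponential moment $\int e^xu$ used there by $\int e^xF(u)$, with $F$ chosen so that the error is quadratic in $w$.

The equation for $w$ absorbs $|w|$ near the front at a linear rate, and this dominates the quadratic error. The absorption is related to the ``phantom front'' of \cite{AHR2}. We derive it from two explicit positive solutions of the limiting equation, which exist for every $f$. Testing the conservation law against a heat kernel centered at the front then gives Theorem~\ref{t.main}.

A finer version of the same identity shows that $m(t)$ has an expansion. Its coefficients are identified by the Laplace transform argument of \cite{BD,BBD1,BBD2}, which is rigorous once the expansion is known to exist.

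\subsection{Organization of the paper}

Section~\ref{s.alg} contains the algebraic identities, and Section~\ref{s.shape} treats convergence in shape. The two theorems are proved in Sections~\ref{s.main} and~\ref{s.fine}.

\section{Algebraic properties of general monostable reactions}\label{s.alg}

We work in the frame moving with speed $2$, and set
\[
\hat u(t,x)=u(t,x+2t),\qquad v=e^x\hat u,\qquad v_0=e^xu_0,\qquad w=-\hat u_x-\eta(\hat u).
\]
We exclude the case $u_0\equiv1$, so that $0<\hat u<1$ for $t>0$. The wave equation reads $f=\eta(2-\eta')$, whence
\be\label{e.ut}
\hat u_t=-w_x-(2-\eta'(\hat u))w.
\ee

The function $\phi=-e^yU'>0$ solves $\phi''=(1-f'(U))\phi$. Its logarithmic derivative $b=\phi'/\phi$ satisfies
\be\label{e.b}
b=1-\eta'(U),\qquad b'=(\eta\eta'')(U),\qquad b'+b^2=1-f'(U).
\ee
As $y\to-\infty$, we have $\phi\to0$, and therefore $b\to b_-:=\sqrt{1-f'(1)}\ge1$. As $y\to+\infty$, we have $\phi\sim\kappa y^\ell$ and $b\to0$. In particular, $\eta\in C^1([0,1])$, $\eta'(0)=1$ and $\eta'(1)\le0$.

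If $\ell=0$, then $\eta''$ is bounded. Indeed, at $+\infty$ we have $\phi'',\phi'=O(e^{-y})$, so $b,b'=O(e^{-y})=O(\eta(U))$. Near $-\infty$, we integrate the identity $(\phi^2b')'=f''(U)\phi^2\eta(U)$. There $\phi^2\eta(U)$ has logarithmic derivative $3b-1\ge1$, and we get $|b'|\le C\eta(U)$.

\subsection{A conservation law with a quadratic error}

When $\ell=0$, define $F$ by $F(0)=0$ and $F'(U(y))=\phi(y)/\kappa$. Then
\be\label{e.F}
\eta F''+(1-\eta')F'=0,\qquad F''(U(y))=-b(y)e^y/\kappa.
\ee
Thus $F''$ is bounded, $F(u)=u+O(u^2)$, and $F(u)$ is comparable to $u$ on $[0,1]$. Set
\[
\begin{array}{llll}
j=e^xF(\hat u),& g=F-\eta F',& B=-e^xF''(\hat u)w^2,&\quad\text{if }\ell=0,\\[2pt]
j=v_x,& g(u)=u-f(u),& B=0,&\quad\text{if }\ell=1,
\end{array}
\]
and let $A=e^xg(\hat u)$ in both cases.

\begin{lem}
We have $g(0)=0$, $|g'(u)|\le Cu$, and
\be\label{e.law}
j_t=j_{xx}-A_x+B.
\ee
\end{lem}
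\noindent{\bf Proof.} If $\ell=1$, differentiate $v_t=v_{xx}-A$. If $\ell=0$, then (\ref{e.ut}) and (\ref{e.F}) give
\[
j_t=-(e^xF'w)_x-e^xw\big[F''w+\eta F''+(1-\eta')F'\big]=-(e^xF'w)_x+B,
\]
while $j_x=A-e^xF'w$. Finally, $g'=2(1-\eta')F'$.~$\Box$

\medskip
Let $\Phi$ be the function $j$ that corresponds to $\hat u=U$. In both cases,
\be\label{e.Phi}
\Phi'=e^yg(U),\qquad\Phi(-\infty)=0,\qquad\Phi(+\infty)=\kappa.
\ee

\subsection{A strict supersolution for the shape defect equation}

Let $\omega=e^xw$ if $\ell=0$, and $\omega=e^x\hat u_t$ if $\ell=1$. Direct differentiation (for $w$, see \cite[Section 4.1]{AHR}) gives
\be\label{e.omega}
\omega_t=\omega_{xx}+Q\omega,\qquad Q=f'(\hat u)-1+(1-\ell)\,\eta''(\hat u)\big(2\eta(\hat u)+w\big).
\ee
When $\hat u=U$, the potential is $Q_0=(-1)^\ell b'-b^2$. It tends to $-b_-^2\le-1$ at $-\infty$ and is $O(U)$ at $+\infty$. We use the weight
\[
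\rho(y)=\min(1,e^{-y/2}).
\]

\begin{lem}\label{l.psi}
For $\beta\in\{0,\frac12\}$ there are $\delta>0$ and a positive $\psi\in C^{1,1}(\R)$ such that
\[
\psi''+Q_0\psi\le-\delta\rho\psi,
\]
$\psi$ is a multiple of $e^{\beta y}$ near $-\infty$, and $\psi'$ has a finite positive limit at $+\infty$.
\end{lem}
\noindent{\bf Proof.} The equation $\psi''+Q_0\psi=0$ has the positive solutions
\[
\psi_+=\frac1\phi\int_{-\infty}^y\phi^2,\quad\psi_-=\frac1\phi\quad(\ell=0);\qquad
\psi_+=\phi,\quad\psi_-=\phi\int_y^\infty\phi^{-2}\quad(\ell=1).
\]
At $+\infty$, we have $\psi_+'\to\kappa$ and $\psi_-'\to0$. At $-\infty$, we have $\psi_\pm'/\psi_\pm\to\pm b_-$. Hence, for large $L$, the solution with $\psi(-L)=1$ and $\psi'(-L)=\beta$ is a combination of $\psi_\pm$ with positive coefficients. It is positive and has a positive slope at $+\infty$.

Since $\int_0^\infty(1+y)(|Q_0|+\rho)<\infty$, both properties persist on $[-L,\infty)$ when $Q_0$ is replaced by $Q_0+\delta\rho$ with $\delta$ small. Extend this perturbed solution by $e^{\beta(y+L)}$ to $y\le-L$, where $\beta^2+Q_0\le-1/2$.~$\Box$

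\section{Convergence in shape}\label{s.shape}

We use four classical facts.
\begin{itemize}
\item[(F1)] For every $c<2$, $u\to1$ uniformly on $|x|\le ct$. If $c=\lambda+1/\lambda>2$ with $\lambda<1$, then $U_c(\xi)=\kappa_ce^{-\lambda\xi}(1+O(e^{-\eps\xi}))$ at $+\infty$, for some $\kappa_c,\eps>0$ \cite{AW}.
\item[(F2)] The solution with initial condition $\one(x\le0)$ converges in shape \cite{KPP,Uchiyama}.
\item[(F3)] Suppose that the difference $D$ of two solutions is initially nonnegative to the left of some point and nonpositive to its right. Then there are no $t>0$ and $x_1<x_2$ with $D(t,x_1)<0<D(t,x_2)$ \cite{KPP,Bramson,Angenent}.
\item[(F4)] A solution of $q_t=q_{xx}+q-q^2$ with nonzero, compactly supported initial condition with values in $[0,1]$ satisfies $\inf_{t\ge1}q(t,2t-\frac32\log(1+t))>0$ \cite{HNRR}.
\end{itemize}
In the rest of the paper, we write
\[
\mu(t)=m(t)-2t,\qquad y=x-\mu(t).
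\]

\begin{prop}\label{p.shape}
Condition (\ref{e.basin}) is necessary for convergence in shape. If it holds, then there is $T_0\ge3$ such that $m(t)$ is well defined and $C^1$ for $t\ge T_0$, and:\\
(a) $\dot\mu\to0$, and $\hat u-U(y)\to0$, $w\to0$ uniformly in $x\ge-2t$;\\
(b) $\hat u+|\hat u_x|+|\hat u_t|\le C\min(1,e^{-7y/8})$;\\
(c) $\mu(t)\ge\mu(s)-\frac32\log(1+t-s)-C$ for all $t\ge s\ge T_0$.
\end{prop}

The proof is a steepness comparison in the spirit of \cite{Bramson,Lau}.

\subsubsection*{Step one: the speed}

Assume (\ref{e.basin}). Since $u(t,\cdot)\le e^{Ct}G_t*u_0$, we have
\be\label{e.time1}
u(1,x)\le C_\lambda e^{-\lambda x}\quad\text{for every }\lambda\in(0,1).
\ee
For small $\delta>0$, the function $p(u)=(1-2\delta)\eta(u)+\delta u$ satisfies $p'+f/p\le2+C\delta$. Let $W=1$ on $x\le0$ and $-W'=p(W)$ on $x>0$. Then $W(x-(2+C\delta)t)$ is a supersolution. As $p'(0)<1$, a translate of $W$ lies above $u(1,\cdot)$. Together with (F1), this shows that, for large $t$, the level $U(0)$ is attained in $x\ge0$, and only at points $2t+o(t)$.

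\subsubsection*{Step two: comparison with truncated faster waves}

Take any $t_n\to\infty$ and $x_n\ge0$ with $u(t_n,x_n)=U(0)$. Fix $h\neq0$, $\lambda=1-\delta\in(\frac12,1)$ and $c=\lambda+1/\lambda=2+\delta^2/\lambda$. Normalize $U_c(0)=U(0)$, and put $\xi=x-x_n-h+c(t_n-s)$. Let $u_n(s,x)$ be the solution with
\[
u_n(1,x)=U_c(\xi)\,\one\big(x\ge\tfrac32\delta t_n\big).
\]
At $s=1$ we have $\lambda\xi=\lambda x+(\delta^2+o(1))t_n$, which is at most $(1-\delta/4)x$ on the support of $u_n(1,\cdot)$. By (\ref{e.time1}), the fact (F3) applies to $u-u_n$ for large $n$. We claim that
\be\label{e.un}
u_n(t_n,x_n+\cdot)\to U_c(\cdot-h)\quad\text{locally uniformly.}
\ee

The truncation is located at $\xi_n=(c-2\lambda-\delta/2+o(1))t_n$. Take a small $\eps\in(0,\delta/4)$, set $\gamma=c-2\lambda-\eps$, and let
\[
\underline u=\kappa_ce^{-\lambda\xi}\big(1-Ke^{-\eps\xi}-e^{-\eps(\xi-\xi_n+\gamma(s-1))}\big).
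\]
Then $\underline u_s-\underline u_{xx}-\underline u=-K\kappa_c\eps\gamma e^{-(\lambda+\eps)\xi}$. Since $f(u)\ge u-Cu^2$, the positive part of $\underline u$ is a subsolution for large $K$, and $\underline u\le u_n\le U_c(\xi)$. Moreover, $\gamma t_n-\xi_n\to+\infty$. Thus, in the variable $\xi$, every limit of $u_n(t_n+\cdot,\cdot)$ is an entire solution that lies between $U_c$ and the steady subsolution $\kappa_ce^{-\lambda\xi}(1-Ke^{-\eps\xi})_+$. The solution starting from this subsolution increases to a wave of speed $c$ with the same tail as $U_c$, that is, to $U_c$. This proves (\ref{e.un}).

If $h>0$, then $u<u_n$ at $(t_n,x_n)$ for large $n$, and (F3) gives
\be\label{e.right}
u(t_n,x_n+y)\le U_c(y-h)\quad\text{for all }y\ge0.
\ee
If $h<0$, it gives $\liminf u(t_n,x_n+y)\ge U_c(y-h)$ for $y\le0$. Now let $h\to0$ and $c\to2$, so that $U_c\to U$ by compactness and uniqueness. We obtain $\limsup u(t_n,x_n+y)\le U(y)$ for $y\ge0$ and $\liminf u(t_n,x_n+y)\ge U(y)$ for $y\le0$. The opposite inequalities follow in the same way from (F2), by applying (F3) to the difference between translates of the step-function solution and $u$. Hence $u(t_n,x_n+\cdot)\to U$, in $C^2_{\rm loc}$ by parabolic regularity.

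\subsubsection*{Step three: proof of (a), (b) and (c)}

The argument above applies to any level in $(0,1)$. For large $t$, we thus have $u_x<0$ wherever a given level is attained in $x\ge0$, so it is attained there exactly once. This gives (\ref{e.shape}) and $\dot m=-u_t/u_x\to2$. As $u_{xx}$ is bounded, $u_x$ converges uniformly as well, and (a) follows. Interior estimates and (\ref{e.right}), with $\lambda=7/8$, give (b).

For (c), note that $u(s,\cdot)\ge U(0)$ on $[m(s)-1,m(s)]$ and $f(u)\ge u-Cu^2$. By (F4), $u(t,\cdot)$ is bounded below by a positive constant at the point $m(s)+2(t-s)-\frac32\log(1+t-s)$. By (b), this point is at most $m(t)+C$.

\subsubsection*{Step four: necessity}

If (\ref{e.shape}) holds, then $m(t+1)-m(t)\to2$ by continuous dependence, so $m(n)/n\to2$ along the integers. If (\ref{e.basin}) fails, there are $\lambda\in(0,1)$ and $x_n\to\infty$ with $\int_{x_n}^{x_n+1}u_0\ge e^{-\lambda x_n}$. Put $\xi=x-x_n-2\lambda(t-1)$, and take $\eps>0$ and then $c_\eps>0$ small. The function
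\[
c_\eps\,e^{-\lambda x_n+(1-\lambda^2-2\eps)(t-1)}e^{-\lambda\xi}\cos(\sqrt\eps\,\xi)\,\one\big(\sqrt\eps|\xi|\le\pi/2\big)
\]
lies below $u$ at $t=1$. It is a subsolution up to the integer time $t_n=\lfloor\lambda x_n/(1-\lambda^2-2\eps)\rfloor$. Hence $u(t_n,\cdot)$ is bounded away from zero at a point $(\lambda+(1-2\eps)/\lambda)t_n+O(1)$. This contradicts $m(t_n)/t_n\to2$.~$\Box$

\medskip
Below, $\eps_r$ denotes various quantities that tend to zero as $r\to\infty$. Proposition~\ref{p.shape} implies that
\be\label{e.A}
|A-e^\mu\Phi'(y)|\le\eps_te^\mu e^{-|y|/2},\qquad |A|\le Ce^\mu e^{-|y|/2},\qquad |Q|+|w|\le C\min(1,e^{-7y/8})
\ee
on $\R$, and that
\be\label{e.Q}
|Q-Q_0(y)|+|w|\le\eps_t\,\rho(y)\quad\text{for }x\ge-2t.
\ee

\section{The front location: proof of Theorem~\ref{t.main}}\label{s.main}

\subsection{The setup and the main lemmas}

Assume (\ref{e.basin}), and define
\[
a(t)=t^{d/2}e^{\mu(t)},\qquad a^*(t)=\max_{[T_0,t]}a,\qquad
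\cL(t)=\frac1{\sqrt{4\pi}}\int|x|^\ell e^{-(x-\mu(t))^2/4t}v_0(x)\,dx.
\]
Completing the square shows that $\Lambda(t,m(t))=\cL(t)/a(t)$.

Let $T$ and $R$ be large, and let $t>2T$. At a time $s\le t$, we write $y=x-\mu(s)$ and
\[
\tau=t-s+R,\qquad\Delta=\mu(t)-\mu(s),\qquad\cG(s,x)=G_\tau(x-\mu(t)),\qquad\av h_s=\int\cG(s,x)h(s,x)\,dx.
\]
The function $\cG$ solves the backward heat equation, and $|\Delta|\le\eps_T\tau$ for $s\in[T,t]$. We follow the quantity
\[
I(s)=\av j_s+\frac{\ell\theta}2\av v_s,\qquad\theta=\frac{\mu(t)}{t+R}.
\]
When $\ell=1$, an integration by parts gives
\be\label{e.tilt}
I(s)=\Big\langle\frac{x-\theta s}{2\tau}\,v\Big\rangle_s .
\ee
Finally, let $\mu^*=\max_{[T,t]}\mu_+$, and define the error term
\[
\mathcal R=\eps_T\sqrt t\,\av{|\omega|}_T+Ce^{-T}\ \ \text{ if }\ell=0,\qquad
\mathcal R=C\mu^*\sqrt t\,\av v_T\ \ \text{ if }\ell=1.
\]
Here and below, $C$ does not depend on $T$, $R$ or $t$, and $\eps_T$ does not depend on $R$ or $t$.

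\begin{lem}\label{l.key}
For all large $T$ and $R$, and all $t\ge t_0(T,R)$,
\[
\Big|\frac\kappa2a(t)-t^{d/2}I(T)\Big|\le(\eps_R+\ell\eps_T)a^*(t)+\mathcal R.
\]
\end{lem}

\begin{lem}\label{l.init}
Fix large $T$ and $R$, and $\eps>0$. For large $t$,
\[
\big|t^{d/2}I(T)-2^{-\ell}\cL(t)\big|+\mathcal R\le(\eps+\eps_T)\cL(t)+\eps a^*(t)+C_{T,R,\eps}.
\]
\end{lem}

We first deduce the theorem, and then prove the lemmas.

\subsubsection*{Proof of Theorem~\ref{t.main}}

By the two lemmas, for every $\eps>0$,
\be\label{e.I}
\big|2^{\ell-1}\kappa\,a(t)-\cL(t)\big|\le\eps\big(a^*(t)+\cL(t)\big)+C_\eps\quad\text{for all }t\ge T_0.
\ee
We claim that
\be\label{e.record}
a^*(t)\le C(1+\cL(t)).
\ee
Choose $s\le t$ with $a(s)=a^*(t)$. Then $a^*(s)=a(s)$, and (\ref{e.I}) gives $a(s)\le C(1+\cL(s))$. If $s<t$, then $\Delta\le0$, so Proposition~\ref{p.shape}(c) and the boundedness of $\dot\mu$ yield $\Delta^2\le C(t-s)$. Since
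\[
\frac{(x-\mu(t))^2}t\le\frac{(x-\mu(s))^2}s+\frac{\Delta^2}{t-s},
\]
we get $\cL(s)\le C\cL(t)$, which proves (\ref{e.record}).

Suppose that $M_\ell=\infty$. If $\cL$ were bounded along a sequence $t_n\to\infty$, then (\ref{e.record}) and Proposition~\ref{p.shape}(c) would give $|\mu(t_n)|\le C\log t_n$, and Fatou's lemma would give a contradiction. Hence $\cL\to\infty$. By (\ref{e.I}) and (\ref{e.record}), $\cL/a\to2^{\ell-1}\kappa$. In particular $a\to\infty$, and (ii) follows.

Suppose that $M_\ell<\infty$. Then $\cL$ and $a$ are bounded. Thus $|\mu(t)|\le C\log t$, the function $\cL$ has a positive limit, and $\mu^*=0$ for large $T$. It remains to show that $a$ has a positive limit. As $t\to\infty$, by dominated convergence, $t^{d/2}I(T)$ tends to
\[
J(T)=\frac1{\sqrt{4\pi}}\int j(T,x)\,dx\quad(\ell=0),\qquad J(T)=\frac1{4\sqrt\pi}\int xv(T,x)\,dx\quad(\ell=1).
\]
Let $t\to\infty$ and then $R\to\infty$ in Lemma~\ref{l.key}. If $\ell=1$, we obtain $\limsup|\frac\kappa2a(t)-J(T)|\le\eps_T$. Hence $a$ converges, and the limit is positive by Proposition~\ref{p.shape}(c). If $\ell=0$, we obtain
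\[
\limsup_{t\to\infty}\Big|\frac\kappa2a(t)-J(T)\Big|\le\eps_T\|\omega(T)\|_{L^1}+Ce^{-T}.
\]
Since $|\omega|\le|v_x|+Cv$ and $|v_t-v_{xx}|\le Cv$, we have
\[
\|\omega(T)\|_{L^1}\le C\|v(T-1)\|_{L^1}\le C\|v(T)\|_{L^1}\le CJ(T).
\]
Also, $J(T)\ge e^{\mu(T)}/C\ge T^{-3/2}/C$. Therefore all limit points of $\frac\kappa2a$ lie between $(1-\eps_T)J(T)$ and $(1+\eps_T)J(T)$. It follows that $\frac\kappa2a$ and $J$ converge to the same positive limit.~$\Box$

\subsection{Proof of Lemma~\ref{l.key}}

\subsubsection*{Step one: absorption at the front}

We first show that
\begin{align}
\int_T^t\av{|B|}_s\,ds&\le\eps_T\av{|\omega|}_T+Ce^{-T}t^{-1/2}&&\text{if }\ell=0,\label{e.abs0}\\
\int_T^tG_\tau(\Delta)e^{\mu(s)}\,ds&\le C\av v_T&&\text{if }\ell=1.\label{e.abs1}
\end{align}
Let $\ell=0$, and take $\psi$ from Lemma~\ref{l.psi} with $\beta=0$. For a large $L$, set $\chi=\psi$ on $y\le L$ and
\[
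\chi(y)=\psi(L)+2\psi'(L)\big(1-e^{-(y-L)/2}\big)\quad\text{for }y\ge L.
\]
For $y\ge L$ we have $\chi''=-\frac12\psi'(L)e^{L/2}\rho$ and $Q_0\chi\le CL\rho$. Thus $\chi$ is positive and bounded, and for some $\delta'>0$,
\[
\chi''+Q_0\chi\le-2\delta'\rho,\qquad|\chi'|\le C\rho,\qquad-y\chi'\le C\rho.
\]
By (\ref{e.omega}), $|\omega|_t\le|\omega|_{xx}+Q|\omega|$ in the sense of distributions. Using (\ref{e.Q}), we find, for large $T$ and $R$,
\[
\frac d{ds}\av{\chi(y)|\omega|}_s\le\Big\langle\Big(\chi''+Q\chi-\dot\mu\chi'-\frac{y-\Delta}\tau\chi'\Big)|\omega|\Big\rangle_s
\le-\delta'\av{\rho|\omega|}_s+C\tau^{-1/2}e^{-2s}.
\]
The last term comes from the region $x\le-2s$, where $|\omega|\le Ce^x$. Integrating in $s$ gives (\ref{e.abs0}), because
\[
|B|\le C|w||\omega|\le\eps_T\rho|\omega|+Ce^x\one(x\le-2s).
\]

Let $\ell=1$. We have $\frac d{ds}\av v_s=-\av A_s$ and
\be\label{e.G}
\cG=G_\tau(\Delta)\exp\Big(\frac{y\Delta}{2\tau}-\frac{y^2}{4\tau}\Big)\le G_\tau(\Delta)e^{|y|/4}.
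\ee
By (\ref{e.A}) and $\int\Phi'=\kappa$, we have $\av A_s\ge\frac\kappa2G_\tau(\Delta)e^{\mu(s)}$ for large $T$ and $R$. As $v\ge0$, this proves (\ref{e.abs1}).

\subsubsection*{Step two: the variation of $I$}

As $t\to\infty$, Proposition~\ref{p.shape} gives $e^{-\mu(t)}I(t)\to\int G_R\Phi$. By (\ref{e.Phi}), this limit is within $\eps_R$ of $\kappa/2$. It remains to integrate over $[T,t]$ the identity
\[
\dot I(s)=\int\cG_xA\,dx+\av B_s-\frac{\ell\theta}2\av A_s,
\]
which follows from (\ref{e.law}). Since $|\cG_x|\le C|y-\Delta|\tau^{-3/2}$,
\be\label{e.dipole}
\Big|\int\cG_xA\,dx\Big|\le\frac{C(1+|\Delta|)e^{\mu(s)}}{\tau^{3/2}}\le\frac{C\log(2+t-s)}{\tau^{3/2}s^{d/2}}\,a^*(t).
\ee
Here we used $(1+\Delta)e^{\mu(s)}\le e^{\mu(t)}$ if $\Delta\ge0$, and Proposition~\ref{p.shape}(c) if $\Delta<0$. The integral of (\ref{e.dipole}) over $[t/2,t]$ is at most $CR^{-1/3}t^{-d/2}a^*(t)$. If $\ell=0$, its integral over $[T,t/2]$ is at most $Ct^{-1}(\log t)a^*(t)$, and (\ref{e.abs0}) completes the proof.

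If $\ell=1$, we still need to bound $\dot I$ on $[T,t/2]$ and $\theta\av A_s$ on $[t/2,t]$. For the first, we use the form $\dot I=-\av{\frac{x-\theta s}{2\tau}A}_s$. By Proposition~\ref{p.shape}(c), $|\mu(s)|+|\theta|s\le2\mu^*+C\log s$. In view of (\ref{e.G}), both quantities are bounded by
\[
\frac Ct(\mu^*+\log s)\,G_\tau(\Delta)e^{\mu(s)}.
\]
By (\ref{e.abs1}), the term with $\mu^*$ contributes at most $t^{-3/2}\mathcal R$. The other term contributes at most
\[
\frac{Ca^*(t)}t\int_T^t\frac{\log s}{\tau^{1/2}s^{3/2}}\,ds\le\frac{C\log T}{\sqrt T}\,t^{-3/2}a^*(t).\qquad\Box
\]

\subsection{Proof of Lemma~\ref{l.init}}

For $s\le T$, the bound $u(s,\cdot)\le e^{Cs}G_s*u_0$ and (\ref{e.basin}) give $\int e^{3x/4}\hat u\,dx\le C_T$ and $e^{3x/4}\hat u\le C_Ts^{-1/2}$. Hence $\int e^{|x|/2}e^x\hat u^2\,dx\le C_Ts^{-1/2}$. Since $|v_t-v_{xx}|\le Ce^x\hat u^2$, Duhamel's formula yields
\[
v(T)=G_T*v_0+r,\qquad\int\big(e^{|x|/2}|r|+|r_x|\big)dx<\infty.
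\]
When $\ell=0$, the functions $j(T)-v(T)$ and $\omega(T)+v_x(T)$ are $O(e^x\hat u^2)$, hence integrable. The test functions in $I$ solve the backward heat equation on $[0,T]$. Using (\ref{e.tilt}) when $\ell=1$, we obtain
\be\label{e.IT}
t^{d/2}I(T)=t^{d/2}\int\Big(\frac x{2(t+R)}\Big)^\ell G_{t+R}(x-\mu(t))\,v_0(x)\,dx+O_T(1).
\ee
Replacing $x^\ell$ by $|x|^\ell$ costs another $O(1)$.

Because $\mu(t)=o(t)$, the integrals $\int|x|^nG_{t+R'}(x-\mu(t))v_0\,dx$, with $n,R'\ge0$ fixed, are at least $e^{-o(t)}$. By (\ref{e.basin}), the region $|x|\ge\delta t$ contributes an exponentially small amount to them, for any $\delta>0$. On $|x|\le\delta t$, the ratio of $G_{t+R'}(x-\mu(t))$ to $G_t(x-\mu(t))$ is $1+O(R'\delta^2)+o(1)$. Thus $R'$ may be replaced by $0$ at the cost of a factor $1+o(1)$. The same concentration on $|x|=o(t)$ gives the claim on $\partial_x\log\Lambda$ made after Theorem~\ref{t.main}. We conclude from (\ref{e.IT}) that
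\[
t^{d/2}I(T)=(2^{-\ell}+o(1))\cL(t)+O_T(1).
\]

It remains to bound $\mathcal R$. If $\ell=0$, the inequality $|G_T'|\le CG_{2T}$ gives $\sqrt t\av{|\omega|}_T\le C\cL(t)+C_T$ for large $t$, as required. If $\ell=1$, we split the integral against $v_0$ at $x=\mu^*/\eps$, and use (\ref{e.basin}) once more:
\[
\mu^*\sqrt t\,\av v_T\le C\eps\cL(t)+\mu^*\Big(C_T+C\int_{-\infty}^{\mu^*/\eps}v_0\,dx\Big)\le C\eps\cL(t)+C_{T,\eps}e^{\mu^*/2}.
\]
Since $e^{\mu^*}\le1+a^*(t)$ and $\eps$ is arbitrary, the lemma follows.~$\Box$

\section{The vanishing corrections: proof of Theorem~\ref{t.fine}}\label{s.fine}

We now assume that $M_\ell<\infty$. By Theorem~\ref{t.main},
\[
\mu=\nu_0+o(1),\qquad\nu_0(t)=-\frac d2\log t+x_0.
\]
In this section, $T$ is a fixed large time, and constants may depend on it. The symbol $\widetilde O$ denotes a bound that holds up to a power of the logarithm.

\subsection{The first step: the rate of convergence}

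\begin{prop}\label{p.rate}
For large $t$, we have $|w|+|\hat u-U(y)|\le Ct^{-1}e^{-y/2}$ on $\R$, and $|\dot\mu|\le C/t$.
\end{prop}
\noindent{\bf Proof.} We begin with the bound
\be\label{e.mass}
\|v(t)\|_{L^1}\le Ct^{-\ell/2}.
\ee
For $\ell=0$, it holds because $J$ converges. For $\ell=1$, we have $\frac d{dt}\int v=-\int A=O(t^{-3/2})$. Write Duhamel's formula for $v(t,\mu(t))=O(t^{-3/2})$, multiply it by $\sqrt{4\pi t}$, and let $t\to\infty$. This gives
\be\label{e.zero}
\int v(T,x)\,dx=\int_T^\infty\!\!\int A\,dx\,ds\qquad(\ell=1),
\ee
and (\ref{e.mass}) follows.

Let $z=x-\nu_0(t)=y+o(1)$, and note that (\ref{e.Q}) holds with $z$ in place of $y$. Where $z$ is comparable to $\sqrt t$, the function $v_t-v_{xx}$ and its $x$-derivative are $O(e^{-c\sqrt t})$, by Proposition~\ref{p.shape}(b). Up to an error of the same size, $\omega$ equals $-v_x$ there if $\ell=0$, and $v_{xx}$ if $\ell=1$. Interior estimates for the heat equation at scale $\sqrt t$, together with (\ref{e.mass}), give
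\be\label{e.edge}
|\omega|\le C_\sigma t^{-1-\ell}\quad\text{at }z=\sigma\sqrt t,\text{ for each }\sigma>0.
\ee

Take $\psi$ from Lemma~\ref{l.psi} with $\beta=1/2$. In the region $x\ge-2t$, $z\le\sigma\sqrt t$, consider
\[
\overline\omega=t^{-1-d/2}\Psi,\qquad\Psi=\psi(z)-\frac{Nz_+^3}t.
\]
If $N\sigma^2$ is small, then $\psi/2\le\Psi\le\psi$ and $|\Psi_z|\le C\psi$. For large $t$, we obtain
\[
t^{1+d/2}\big(\overline\omega_t-\overline\omega_{xx}-Q\overline\omega\big)\ge\frac\delta2\rho\psi+\frac{6Nz_+-C\psi-N|Q|z_+^3}t,
\]
with $C$ independent of $N$. Choose $N$ so that $6Nz\ge C\psi$ for $z\ge1$, and then choose $\sigma$. Since $|Q|z_+^3=O(\rho\psi)$, the right side is nonnegative for large $t$. A multiple of $\overline\omega$ dominates $|\omega|$ at a large initial time, at $z=\sigma\sqrt t$ by (\ref{e.edge}), and at $x=-2t$, where $|\omega|\le Ce^{-2t}$. Hence $|\omega|\le C\overline\omega$ in the region, and so
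\be\label{e.omegabound}
e^{-x}|\omega|\le Ct^{-1}e^{-y/2}.
\ee
Outside the region, (\ref{e.omegabound}) follows from Proposition~\ref{p.shape}(b).

The estimates in the proposition are trivial for $x\le-2t$, so let $x\ge-2t$. If $\ell=0$, then (\ref{e.omegabound}) is the bound on $w$. If $\ell=1$, it bounds $\hat u_t$, and we get the bound on $w$ by integrating (\ref{e.ut}) from $x=-2t$, since $2-\eta'(\hat u)\ge3/4$ for large $|y|$. Next, $D=\hat u-U(y)$ vanishes at $y=0$ and solves
\[
D_y+\frac{\eta(\hat u)-\eta(U)}{\hat u-U}\,D=-w.
\]
The coefficient is bounded. It is at least $3/4$ for large $y$, and at most $1/4$ for large $-y$. Integrating from $y=0$ in both directions gives the bound on $D$.

Finally, $\dot\mu=-\hat u_t/\hat u_x$ at $y=0$, and $\hat u_t=O(1/t)$ there. For $\ell=1$ this is (\ref{e.omegabound}). For $\ell=0$ it follows from (\ref{e.ut}) and interior estimates for (\ref{e.omega}).~$\Box$

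\medskip
This proves (\ref{e.rate}). It also shows that translating $U$ changes $m(t)$ by a constant plus $O(1/t)$. We may therefore choose the translate for which
\be\label{e.center}
\int y\,\Phi'(y)\,dy=0.
\ee
Propositions~\ref{p.shape}(b) and~\ref{p.rate} give
\be\label{e.fineA}
j(t,\mu(t))=e^\mu\big(\Phi(0)+O(t^{-1})\big),\quad A=e^\mu\big(\Phi'(y)+O(t^{-1}e^{-|y|/4})\big),\quad|B|\le Ct^{-9/4}e^{-|y|/11}.
\ee
For the last bound, we interpolated in $e^yw^2\le C\min(t^{-2},e^{-3|y|/4})$.

\subsection{The second step: existence of an expansion}

\begin{prop}\label{p.exp}
If $M_{\ell+2}<\infty$, there are $k_1\in\R$ and a polynomial $P$ with $P(0)=0$ such that
\be\label{e.exp}
\mu(t)=\nu_0(t)+\frac{k_1}{\sqrt t}+\frac{P(\log t)}t+O\Big(\frac1t\Big).
\ee
\end{prop}

The proof rests on Duhamel's formula for (\ref{e.law}) at $x=\mu(t)$, which we split at time $t/2$. We write $\tau=t-s$, $\Delta=\mu(t)-\mu(s)$, and
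\[
E(t)=\big(G_{t/2}*j(t/2,\cdot)\big)(\mu(t)).
\]

\subsubsection*{The times after $t/2$}

Here $|\Delta|\le C\tau/t$. Set $K(\tau,\cdot)=G_\tau'*\Phi'=\partial_\tau G_\tau*\Phi$. Since
\[
\int|G_\tau'(\Delta-y)|e^{-|y|/4}dy\le C\min(\tau^{-1/2},\tau^{-3/2}),
\]
Duhamel's formula and (\ref{e.fineA}) give
\be\label{e.late}
\Phi(0)=e^{-\mu(t)}E(t)-\int_0^{t/2}e^{-\Delta}K(\tau,\Delta)\,d\tau+O(t^{-1}).
\ee
For $\tau\le1$, we have $K=O(\tau^{-1/2})$ and $\partial_\Delta K=O(\tau^{-1})$. For $\tau\ge1$ and bounded $\Delta$, a Taylor expansion of $G_\tau$ and (\ref{e.center}) give
\[
K(\tau,0)=O(\tau^{-5/2}),\qquad\partial_\Delta K=-\frac\kappa{4\sqrt\pi}\tau^{-3/2}+O(\tau^{-5/2}).
\]
Therefore
\[
e^{-\Delta}K(\tau,\Delta)=K(\tau,0)-\frac\kappa{4\sqrt\pi}\frac{\Delta e^{-\Delta}}{\tau^{3/2}}+O\big(t^{-1}\min(\tau^{-1/2},\tau^{-3/2})\big).
\]
Moreover, $\int_0^\infty K(\tau,0)d\tau=\kappa/2-\Phi(0)$. Thus (\ref{e.late}) becomes $e^{-\mu}E=\frac\kappa2(1-\mathcal N[\mu])+O(1/t)$, where
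\[
\mathcal N[\mu](t)=\frac1{2\sqrt\pi}\int_{t/2}^t\frac{(\mu(t)-\mu(s))\,e^{\mu(s)-\mu(t)}}{(t-s)^{3/2}}\,ds=O(t^{-1/2}).
\]
Taking logarithms, we arrive at
\be\label{e.volterra}
\mu(t)+\frac d2\log t=\log\Big(\frac2\kappa\,t^{d/2}E(t)\Big)+\mathcal N[\mu](t)+O(t^{-1}).
\ee
If $|\dot\nu|\le C/t$ and $D(t)=\sup_{[t/2,t]}|\mu-\nu|$, then
\be\label{e.N}
\big|\mathcal N[\mu]-\mathcal N[\nu]\big|(t)\le C\int_0^{t/2}\min\Big(D(t),\frac\tau t\Big)\frac{d\tau}{\tau^{3/2}}\le C\sqrt{\frac{D(t)}t}.
\ee

\subsubsection*{The times before $t/2$}

Define
\[
h(\sigma)=\frac{(1-\sigma)^{-3/2}\one(\sigma<1/2)-\ell}{4\sqrt\pi\,\sigma^\ell},\qquad
\alpha(t,s)=s^\ell\int(\mu(t)-x)A(s,x)\,dx.
\]
Note that $|h(\sigma)|\le C/(1+\sigma)$ and $|h(\sigma)-h(0^+)|\le C\sigma$. We claim that there are a constant $c_0$ and a polynomial $\Pi$ such that
\be\label{e.early}
t^{d/2}E(t)=c_0+H(t)+\frac{\Pi(\mu(t))}t+O(t^{-1}),\qquad H(t)=\frac1t\int_T^\infty h(s/t)\,\alpha(t,s)\,ds.
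\ee
Indeed, with $\xi=\mu(t)-x$,
\[
E(t)=\int G_{t-T}(\xi)j(T,x)\,dx+\int_T^{t/2}\!\!\int\big(G_\tau(\xi)B-G_\tau'(\xi)A\big)\,dx\,ds.
\]
We multiply by $t^{d/2}$ and use $e^{-r}=1-r+O(\min(r,r^2))$ in each kernel.

Since $v(T)$ is comparable to $G_T*v_0$, it has a finite moment of order $\ell+2$. Also,
\[
|\xi|^\ell\min(\xi^2/t,\xi^4/t^2)\le C|x|^{\ell+2}/t+\widetilde O(t^{-2}).
\]
So, up to terms of the form $\Pi(\mu(t))/t+O(1/t)$, the first integral contributes a constant if $\ell=0$. If $\ell=1$, after an integration by parts, it contributes $-\frac1{4\sqrt\pi}\int\xi v(T)dx$. By (\ref{e.zero}), this is a constant minus $\frac1{4\sqrt\pi}\int_T^\infty\!\int\xi A$, which accounts for the term $-\ell$ in $h$.

The term with $B$ contributes a constant plus $\Pi(\mu(t))/t+O(1/t)$, because $\int_T^\infty\!\int s(1+x^4)|B|<\infty$. In the term with $A$, the part that is linear in $\xi$ gives the rest of $H$. The cubic part is a multiple of $t^{\ell-2}\int_T^{t/2}(1-s/t)^{-5/2}\int\xi^3A$. This is $\widetilde O(t^{-3/2})$ if $\ell=0$, and $t^{-1}\int_T^\infty\!\int\xi^3A+\widetilde O(t^{-3/2})$ if $\ell=1$. The remainder is $\widetilde O(t^{-2})$. This proves (\ref{e.early}).

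\subsubsection*{Proof of Proposition~\ref{p.exp}}

We use (\ref{e.volterra}) and (\ref{e.early}) three times. By (\ref{e.center}) and (\ref{e.fineA}),
\be\label{e.alpha}
\alpha(t,s)=\mu(t)\alpha_0(s)-\alpha_1(s),\qquad\alpha_n(s)=\kappa s^{-1/2}a(s)\mu(s)^n+\widetilde O(s^{-3/2}).
\ee

First, (\ref{e.A}) gives $|\alpha(t,s)|\le Cs^{-1/2}(1+|\log(s/t)|)$, so $H=O(t^{-1/2})$. Hence $c_0=\frac\kappa2e^{x_0}$ and $\mu=\nu_0+O(t^{-1/2})$.

Second, we insert this in (\ref{e.alpha}):
\[
\alpha(t,s)=\frac d2\kappa e^{x_0}s^{-1/2}\log(s/t)+O\big((s^{-1}+(st)^{-1/2})\log(st)\big).
\]
Thus $H=c_1t^{-1/2}+\widetilde O(t^{-1})$. By scaling, $\mathcal N[\nu_0]$ is a multiple of $t^{-1/2}$. Using (\ref{e.N}), we get $\mu=\nu_1+O(t^{-3/4})$, where $\nu_1=\nu_0+k_1t^{-1/2}$ for some $k_1$.

Third, it follows that $\alpha_n(s)=s^{-1/2}p_n(\log s)+s^{-1}q_n(\log s)+\widetilde O(s^{-5/4})$, with polynomials $p_n$ and $q_n$. We substitute $s=t\sigma$ in the two explicit terms, and replace $h$ by $h(0^+)$ in the remainder. The bounds on $h$ give
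\[
\int_T^\infty h(s/t)\alpha_n(s)\,ds=t^{1/2}\tilde p_n(\log t)+\tilde q_n(\log t)+\widetilde O(t^{-1/4}),
\]
with polynomials $\tilde p_n$ and $\tilde q_n$. As the leading term of $H$ is already known, $H=c_1t^{-1/2}+q(\log t)/t+\widetilde O(t^{-5/4})$ for a polynomial $q$. Furthermore, $\mathcal N[\nu_2]=\mathcal N[\nu_0]+O(1/t)$ for every function of the form $\nu_2=\nu_1+P(\log t)/t$. For a suitable polynomial $P$ with $P(0)=0$, equation (\ref{e.volterra}) thus reads
\[
\mu-\nu_2=\mathcal N[\mu]-\mathcal N[\nu_2]+O(t^{-1}).
\]
By (\ref{e.N}), the finite quantity $S(t)=\max_{T\le s\le t}s|\mu(s)-\nu_2(s)|$ satisfies $S\le C+C\sqrt S$. Hence it is bounded.~$\Box$

\subsection{The third step: the coefficients and the moment condition}

Here we follow the singularity analysis of \cite{BBD1,BBD2}. For small $\eps>0$, let
\[
Z(\eps)=\int_T^\infty\!\!\int e^{-\eps^2t-\eps x}A(t,x)\,dx\,dt.
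\]
Call a function of $\eps$ \emph{regular} if it equals a Laurent polynomial plus $O(\eps^d)$ as $\eps\downarrow0$.

\begin{lem}\label{l.moment}
The function $Z$ is regular if and only if $M_{\ell+2}<\infty$.
\end{lem}

\begin{lem}\label{l.coef}
Suppose that (\ref{e.exp}) holds. Then $Z$ is regular if and only if (\ref{e.exp}) is the expansion stated in Theorem~\ref{t.fine}.
\end{lem}

These lemmas finish the proof of Theorem~\ref{t.fine}. If $M_{\ell+2}<\infty$, then (\ref{e.exp}) holds and $Z$ is regular, so the coefficients are as stated. Conversely, if the stated expansion holds, then $Z$ is regular, so $M_{\ell+2}<\infty$.

\subsubsection*{Proof of Lemma~\ref{l.moment}}

Multiply (\ref{e.law}) by $e^{-\eps^2t-\eps x}$ and integrate. By (\ref{e.mass}), there is no contribution from $t=\infty$, and
\[
\eps Z(\eps)=e^{-\eps^2T}\int e^{-\eps x}j(T,x)\,dx+\int_T^\infty\!\!\int e^{-\eps^2t-\eps x}B\,dx\,dt.
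\]
The last term vanishes if $\ell=1$. If $\ell=0$, it is affine in $\eps$ up to $O(\eps^2)$, by (\ref{e.fineA}). Let $\varrho=j(T)$ if $\ell=0$, and $\varrho=v(T)$ if $\ell=1$. In both cases $\varrho$ is comparable to $G_T*v_0$, and $\varrho\le Ce^x$. We see that $Z$ is regular exactly when the bounded function $\int_0^\infty e^{-\eps x}\varrho\,dx$ is a polynomial up to $O(\eps^{\ell+2})$.

This holds if $M_{\ell+2}<\infty$, by Taylor's formula. Conversely, if it holds, the finite difference of order $\ell+2$ with step $\eps$ gives
\[
\int_0^\infty(1-e^{-\eps x})^{\ell+2}\varrho\,dx=O(\eps^{\ell+2}).
\]
Fatou's lemma then yields $M_{\ell+2}<\infty$.~$\Box$

\subsubsection*{Proof of Lemma~\ref{l.coef}}

Put $\zeta=1-\frac d2(1-\eps)$. By (\ref{e.fineA}) and (\ref{e.exp}), for complex $\eps$ in a small disk,
\[
\int e^{-\eps x}A\,dx=c(\eps)\Big\{t^{\zeta-1}\Big[1+(1-\eps)\Big(\frac{k_1}{\sqrt t}+\frac{P(\log t)}t\Big)\Big]+r(t,\eps)\Big\}.
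\]
Here $c$ and $r$ are analytic in $\eps$, $c(0)\ne0$, and $|r|\le Ct^{-1-d/2+2|\eps|}$. Cauchy's estimates give
\[
r=\sum_{n<d}r_n(t)\eps^n+O(\eps^dt^{-5/4}),\qquad r_n=O(t^{-1-d/2}\log^nt).
\]
Expanding $e^{-\eps^2t}$ to order $\ell$ shows that $\int_T^\infty e^{-\eps^2t}r_n\,dt$ is a polynomial plus $O(\eps^d|\log\eps|^n)$. So the contribution of $r$ to $Z$ is regular.

For the other terms we use the identity
\[
\int_T^\infty e^{-\eps^2t}t^{z-1}dt=\Gamma(z)\eps^{-2z}-\sum_{n\ge0}\frac{(-\eps^2)^nT^{n+z}}{n!\,(n+z)},\qquad z\ne0,-1,\dots,
\]
at $z=\zeta$ and $z=\zeta-\frac12$, and its $z$-derivatives at $z=\zeta-1$. The series are meromorphic in $\eps$ near $0$, hence regular. Thus $Z$ is regular if and only if the following function is:
\be\label{e.sing}
\eps^{d-2}e^{-d\eps\log\eps}\Big\{Y(\eps)+\eps^2\Gamma(-\tfrac d2)P(-2\log\eps)\Big(1+O\Big(\frac1{|\log\eps|}\Big)\Big)\Big\},
\ee
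where
\[
Y(\eps)=\Gamma(\zeta)+(1-\eps)k_1\eps\,\Gamma(\zeta-\tfrac12)=Y_0+Y_1\eps+O(\eps^2).
\]
The term $\eps^{d-1}\log\eps$ in (\ref{e.sing}) forces $Y_0=0$. When $Y_0=0$, the logarithms at order $\eps^d$ cancel, and (\ref{e.sing}) is regular, exactly when
\[
P(X)=k_2X,\qquad k_2=-\frac{d\,Y_1}{2\Gamma(-d/2)}.
\]

Let $\gamma_E$ be Euler's constant. If $d=1$, then
\[
Y_0=\sqrt\pi+2k_1,\qquad Y_1=-\frac{\sqrt\pi}2(\gamma_E+2\log2)-(2+\gamma_E)k_1.
\]
This gives $k_1=-\sqrt\pi/2$, $Y_1=\sqrt\pi(1-\log2)$ and $k_2=(1-\log2)/4$. If $d=3$, then
\[
Y_0=-2\sqrt\pi-\frac23k_1,\qquad Y_1=-3\sqrt\pi(2-\gamma_E-2\log2)+\Big(\gamma_E-\frac13\Big)k_1.
\]
This gives $k_1=-3\sqrt\pi$, $Y_1=-\sqrt\pi(5-6\log2)$ and $k_2=\frac98(5-6\log2)$.~$\Box$

\end{document}
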